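\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Nonbranching in nonsmooth spacetimes]{Nonbranching of geodesics from lower Ricci curvature bounds on nonsmooth spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that maximizing causal geodesics do not branch in a spacetime with a locally Lipschitz metric whose timelike Ricci curvature is bounded below in the sense of distributions. For timelike geodesics this settles a conjecture of Braun and S\'alamo Candal. For null geodesics a bound near the null directions is enough. We also exclude branching in timelike directions for two rougher classes of metrics. The first consists of $W^{1,p}$ metrics, with $p$ larger than the dimension, which satisfy the same distributional bound. The second consists of H\"older metrics with the timelike measure contraction property.
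\end{abstract}

\maketitle

\section{Introduction}

Lower bounds on the timelike Ricci curvature can be imposed on a nonsmooth spacetime in two ways. One can read the Ricci tensor as a distribution, as in the low regularity singularity theorems \cite{G,KOSS,CGHKS}. One can also require convexity of an entropy along optimal transport, as proposed by Cavalletti and Mondino \cite{CM}. Locally Lipschitz metrics are a central class for both approaches, since they describe thin shells, matched spacetimes and impulsive gravitational waves.

Below the regularity $C^{1,1}$ two maximizing geodesics may run together and then separate, and much of the theory assumes that this does not happen. Braun and S\'alamo Candal \cite{BS} proved that a globally hyperbolic Lipschitz spacetime with a distributional lower bound has the timelike measure contraction property. Several of their further conclusions need timelike nonbranching as a hypothesis. They conjectured that it follows from the curvature bound, and that it does so in even lower regularity; see the abstract and Remark 1.5 of \cite{BS}. Here we prove the conjecture for Lipschitz metrics, together with a null counterpart and an extension below Lipschitz regularity.

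Timelike nonbranching is known under lower bounds on the timelike sectional curvature \cite{KS}, and for impulsive gravitational waves, whose geodesics can be studied explicitly \cite[Proposition 3.3]{MRS}. Much more is known in positive signature. Rajala \cite{R} showed that strong displacement convexity of the R\'enyi entropy makes almost every geodesic from a given point unique, because branching would change the entropy too quickly. Rajala and Sturm \cite{RS} developed this into essential nonbranching. Deng \cite{D}, building on Colding and Naber \cite{CN}, proved that no geodesic of an $RCD(K,N)$ space branches. His proof relies on the heat flow, which is not available on a spacetime. Our argument is closer in spirit to that of \cite{R}.

A spacetime $(M,g)$ is a smooth manifold of dimension $n+1\ge2$ with a continuous time-oriented metric of signature $(-,+,\dots,+)$. We write $|\cdot|$ for the norm of an auxiliary Riemannian metric. A \emph{maximizer} is a causal curve of greatest Lorentzian length between its endpoints. Let $\gamma_1,\gamma_2\colon[a,b]\to M$ be maximizers, both future or both past directed, parametrized by auxiliary arclength. They \emph{branch} at $\gamma_1(s)$, where $a<s<b$, if they agree on $[a,s]$ and on no longer interval $[a,s']$.

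We say that the \emph{timelike Ricci curvature is locally bounded below} if every point has a neighbourhood and a constant $\kappa>0$ such that
\begin{equation}\label{eq:ric}
 \Ric(X,X)\ge-\kappa|X|^2
\end{equation}
as distributions, for all smooth timelike vector fields $X$ on open subsets of the neighbourhood. This includes the strong energy condition and every bound $\Ric(X,X)\ge K|g(X,X)|$ with $K\in\R$.

\begin{theorem}\label{thm:lip}
Let $g$ be locally Lipschitz, with timelike Ricci curvature locally bounded below. Then timelike maximizers do not branch.
\end{theorem}

The theorem concerns every timelike maximizer, and it needs no causality or completeness assumption. In particular the nonbranching hypothesis can be deleted from the results listed in \cite[Remark 1.5]{BS}. Among them are isoperimetric-type inequalities, representation formulas for the d'Alembertian and a volume incompleteness theorem. We also obtain a Lorentzian version of the uniqueness theorem of \cite{R}.

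\begin{corollary}\label{cor:unique}
Let $(M,g)$ be globally hyperbolic, with $g$ locally Lipschitz and $\Ric(X,X)\ge0$ for all smooth timelike $X$. Then for every $o\in M$ almost every point of $I^+(o)$ is joined to $o$ by exactly one maximizer.
\end{corollary}

Theorem \ref{thm:lip} follows from a result for rougher metrics. The contraction inequality in its second case is a consequence of the timelike measure contraction property in the two time orientations. That case therefore involves no derivatives of $g$.

\begin{theorem}\label{thm:rough}
Assume one of the following.
\begin{enumerate}
\item[(i)] $g\in W^{1,p}_{\mathrm{loc}}$ for some $p>n+1$, and the timelike Ricci curvature is locally bounded below.
\item[(ii)] $g$ is locally H\"older continuous and globally hyperbolic, and some measure $m$ with continuous positive density satisfies the contraction inequality \eqref{eq:mc}.
\end{enumerate}
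Then two maximizers cannot branch at a point where their common tangent is timelike.
\end{theorem}

For a Lipschitz metric a maximizer of positive length has a timelike tangent everywhere. For H\"older metrics this can fail, and we do not know whether a curvature bound restores it.

\begin{question}
Under the assumptions of Theorem \ref{thm:rough}, can a maximizer of positive length have a null tangent at an interior point?
\end{question}

\subsection{Null geodesics}

Branching is also an issue for light rays. For instance, it appears as an extra alternative in the $C^1$ Hawking--Penrose theorem of \cite{KOSS}. We say that the \emph{null Ricci curvature is locally bounded below} if every point has a neighbourhood and constants $\kappa,c>0$ such that \eqref{eq:ric} holds there for all smooth local fields with $-c|X|^2<g(X,X)<0$. This follows from the timelike bound. It is a weak form of the distributional null energy condition of \cite{G}.

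\begin{theorem}\label{thm:null}
Let $g$ be locally Lipschitz, with null Ricci curvature locally bounded below. Then null maximizers do not branch.
\end{theorem}

Thus under the assumptions of Theorem \ref{thm:lip} no two maximizers branch. In all these results both branches are maximizing. We make no claim about other solutions of the geodesic equation.

Section \ref{sec:prelim} collects the background. Theorems \ref{thm:lip} and \ref{thm:rough} and Corollary \ref{cor:unique} are proved in Section \ref{sec:time}, and Theorem \ref{thm:null} in Section \ref{sec:null}.

\section{Preliminaries}\label{sec:prelim}

For smooth Lorentzian geometry we refer to \cite{BEE}. The time separation is denoted by $\ell$, and the chronological and causal futures by $I^+$ and $J^+$. In coordinates, $\nabla$, $|\cdot|$ and the dot product are Euclidean. Given a measure $m$ and a bounded vector field $V$, the inequality $\Div V\le C$ means that
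\[
 -\int V\cdot\nabla\varphi\,dm\le C\int\varphi\,dm
\]
for all compactly supported Lipschitz functions $\varphi\ge0$. The constant $C$ may change from line to line.

\subsection{Maximizers}

We use the following known facts.
\begin{enumerate}
\item[(F1)] A globally hyperbolic spacetime with continuous metric is strongly causal, and any two causally related points are joined by a maximizer \cite{S}.
\item[(F2)] If $g$ is locally H\"older, maximizers parametrized by auxiliary arclength are $C^1$. If $g$ is locally Lipschitz, the tangent of a maximizer is everywhere timelike or everywhere null \cite[Propositions 1.2 and 1.3]{LLS}.
\item[(F3)] If $g$ is locally Lipschitz, then $I^+(o)$ is open, its points are reached by piecewise smooth timelike curves, and $J^+(o)\subset\overline{I^+(o)}$ \cite{CG}. If $g$ is also globally hyperbolic, the causal relation is closed and $\ell$ is continuous on it \cite{S,KS}.
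\end{enumerate}

\subsection{Measure contraction}

Let $o\in M$ and let $E$ be a compact subset of $I^+(o)$ or of $I^-(o)$. For $0<\lambda<1$, start at any point of $E$ and follow any maximizer towards $o$ for the fraction $\lambda$ of its length. Let $E_\lambda$ be the set of points so reached. The \emph{contraction inequality} requires that for every $o$ and every compact $K\subset I^\pm(o)$ there be a constant $C$ with
\begin{equation}\label{eq:mc}
 m(E_\lambda)\ge(1-C\lambda)\,m(E)\qquad\text{for all compact }E\subset K\text{ and }0<\lambda<1.
\end{equation}
The timelike measure contraction properties of \cite{CM,B} bound the entropy of a probability measure concentrated on $E_\lambda$. They give \eqref{eq:mc} by Jensen's inequality. Under the assumptions of Corollary \ref{cor:unique} one has
\begin{equation}\label{eq:bm}
 \vol_g(E_\lambda)\ge(1-\lambda)^{n+1}\vol_g(E)
\end{equation}
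for compact $E\subset I^+(o)$, by \cite[Theorem 1.6]{BS}.

\subsection{Normalized coordinates}\label{sec:chart}

Let $g$ be $\alpha$-H\"older near a point. For $W^{1,p}$ metrics with $p>n+1$ this holds by Morrey's inequality. Choose coordinates $y=(t,x)\in\R\times\R^n$ centred at the point, with $\partial_t$ future directed and $g(0)$ equal to the Minkowski metric $\eta$. Replacing the coefficients $g(y)$ by $g(ry)$ preserves maximizers and the form of our curvature hypotheses. Given $\delta>0$, for every sufficiently small $r$ we can then cut off $g-\eta$ outside a neighbourhood of $\B=\{|y|\le100\}$ so that
\begin{equation}\label{eq:flat}
 \sup|g-\eta|\le\delta,\qquad [g]_{C^\alpha}\le\delta\qquad\text{on }\R^{1+n}.
\end{equation}

The \emph{slope} of a vector $(v^0,\bar v)$ is $\bar v/v^0$. We use the word only when $v^0>0$, and bounds on a slope refer to its norm. For small $\delta$, future causal vectors have slope at most $2$, and vectors of slope at most $2/3$ are timelike. Every metric satisfying \eqref{eq:flat} is therefore globally hyperbolic.

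All causal curves between the points used below stay well inside $\B$. So the arcs of maximizers of $M$ which we consider remain maximizers. In case (ii) of Theorem \ref{thm:rough} the converse holds as well, by strong causality, once $r$ is small. Hence \eqref{eq:mc} can be used in these coordinates.

\subsection{Mollification}

The fully covariant curvature tensor has the form $\partial F+Q(g,\partial g)$. Here $F$ is linear in $\partial g$ with constant coefficients, and $Q$ is quadratic in $\partial g$. The Ricci tensor is its contraction with $b=g^{-1}$, where $b\,\partial F$ means $\partial(bF)-F\partial b$. Let $\rho_\eps\ge0$ be a standard mollifier supported in the ball of radius $\eps$. The next lemma is a version of the commutator lemma of \cite{DL}; compare \cite{CGHKS}.

\begin{lemma}\label{lma:moll}
Let $g\in W^{1,p}_{\mathrm{loc}}(\R^{1+n})$ with $n+1<p\le\infty$, and put $g_\eps=g*\rho_\eps+\Lambda\eps\,dt^2$ for a fixed $\Lambda\ge0$. Then $\Ric[g_\eps]-\Ric[g]*\rho_\eps$ is bounded in $L^{p/2}(\B)$ as $\eps\downarrow0$. If $p<\infty$, it tends to zero in this space.
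\end{lemma}

\begin{proof}
Both claims are clear for the terms coming from $Q$. With $b_\eps=g_\eps^{-1}$, the remaining term is
\[
 b_\eps(\partial F*\rho_\eps)-(b\,\partial F)*\rho_\eps
 =\int\big(b_\eps-b(\cdot-z)\big)F(\cdot-z)\,\partial\rho_\eps(z)\,dz+(F\partial b)*\rho_\eps .
\]
For $|z|\le\eps$ we have $\|b_\eps-b(\cdot-z)\|_{L^p}\le C\eps$. So this expression is bounded in $L^{p/2}$ by $C\|F\|_{L^p}$, for any function $F$. For smooth $F$ the left-hand side tends to zero uniformly. Density completes the proof when $p<\infty$.
\end{proof}

\section{Proof for the timelike nonbranching}\label{sec:time}

We first compare the proof with \cite{R}, two of whose ideas have analogues here. The first is that a bound on the compression of a transport is available without uniqueness of geodesics, and is enough for integrating the derivative of a function along them. The second is that branching forces an abrupt change of the R\'enyi entropy. In \cite{R} the second idea needs convexity along every transport and a set of branching geodesics of positive measure. We have neither.

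We therefore thicken a single branching pair. Suppose that the two geodesics go from $o$ to $q_1$ and $q_2$. Let $e_1,e_2\ge0$ be their excess functions, in the manner of Abresch and Gromoll \cite{AG}, and put $u=\sigma+e_1+e_2$ with $\sigma>0$. Adding the potential $u$ to the R\'enyi entropy gives
\[
 \inf_{\rho\ge0}\int\big(-\rho^{1-1/N}+u\rho\big)\,dm=-c_N\int u^{1-N}dm .
\]
For large $N$ the last integral blows up as $\sigma\downarrow0$ near any point shared by maximizers to $q_1$ and to $q_2$. It stays bounded beyond the last shared point. We will show that the curvature bound forbids so fast a change.

The estimate works because the difference of two d'Alembert comparison inequalities is elliptic, a fact familiar from the splitting theorems \cite{Ga,BGMOS}. We use it for two different combinations of $e_1$ and $e_2$, and so control both gradients with the same weight.

We begin with the regularity of maximizers. The compression bounds and the entropy estimate then follow as separate lemmas. The first lemma is a uniform version, for timelike chords, of the argument in \cite{LLS}.

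\begin{lemma}\label{lma:reg}
There is $C_0=C_0(n,\alpha)$ with the following property. Let $g$ satisfy \eqref{eq:flat} with $\delta$ small in terms of $n$ and $\alpha$. Let $y'-y$ have slope less than $1/4$ and time component less than $3$.
\begin{enumerate}
\item[(a)] Every maximizer from $y$ to $y'$ is a graph $(t,x(t))$ with $[x']_{C^{\alpha/2}}\le C_0$, and $x'$ stays within $C_0\sqrt\delta$ of the slope of $y'-y$.
\item[(b)] The function $\ell(y,\cdot)$ is Lipschitz near $y'$. If it is differentiable at $y'$, its differential there is $-g(V,\cdot)$, where $V$ is the future unit tangent at $y'$ of any maximizer from $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an arc of the maximizer over a time interval of length $r$, whose chord has slope $v$ with $|v|\le1/2$. Let $v_1,v_2$ be the slopes of the chords of its two halves, so that $v=(v_1+v_2)/2$. Freeze $g$ at an endpoint of the arc to get $\bar g$, and put $P(w)=-\bar g((1,w),(1,w))$. Along the arc and its chord, replacing $\bar g$ by $g$ changes $P(w)$ by at most $\omega=C\delta r^\alpha$ when $|w|\le2$.

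The function $\Phi=\sqrt{P+\omega}$ is uniformly concave on the ellipsoid where it is defined. Comparison with the chord and Jensen's inequality give
\[
 r\big(\Phi(v)-C\omega\big)\le\text{length of the arc}\le\tfrac r2\big(\Phi(v_1)+\Phi(v_2)\big).
\]
Hence $|v_1-v_2|\le C\sqrt\delta\,r^{\alpha/2}$. These errors are summable under dyadic subdivision. So all dyadic chords have slope at most $1/2$, and $x'$ is almost everywhere within $C\sqrt\delta$ of the slope of $y'-y$. The subdivision can now be started from any interval. On an interval of length $r$ it bounds the oscillation of $x'$ by $C\sqrt\delta\,r^{\alpha/2}$. This proves (a).

Let $h=|y''-y'|$ be small. Leave a maximizer to $y'$ at coordinate time $10h$ before its end, and go straight to $y''$. The new segment has slope at most $2/3$, so $\ell(y,y'')\ge\ell(y,y')-Ch$. Exchanging $y'$ and $y''$ gives the Lipschitz bound. If $\xi$ is the differential at $y'$, the reverse triangle inequality gives $\xi(w)\ge\sqrt{-g(w,w)}$ for future timelike $w$, with equality at $w=V$. Differentiating in $w$ at $V$ gives $\xi=-g(V,\cdot)$.
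\end{proof}

For the next two lemmas we use normalized coordinates. Fix a point $o$ at time $-1$ and points $q_1,q_2$ at time $1$, all three within distance $\delta$ of the $t$-axis. Let $O$ be the open set of points $y$ for which $y-o$, $q_1-y$ and $q_2-y$ all have slope less than $(C_0+2)\sqrt\delta$. On $O$ define
\begin{equation}\label{eq:AB}
 \begin{aligned}
 A&=\ell(o,\cdot),& V_0&=-g^{-1}\nabla A,\\
 B_i&=\ell(o,q_i)-\ell(\cdot,q_i),\qquad& V_i&=-g^{-1}\nabla B_i\qquad(i=1,2).
 \end{aligned}
\end{equation}
By Lemma \ref{lma:reg} and its time reverse, the functions are locally Lipschitz. Almost everywhere the three fields are future unit tangents of maximizers, and they lie within $C\sqrt\delta$ of $\partial_t$. The compression bounds we need are
\begin{equation}\label{eq:div}
 \Div V_0\le C,\qquad \Div V_1\ge-C,\qquad \Div V_2\ge-C.
\end{equation}
Comparison inequalities of this type were derived from measure contraction in \cite{BBC,BS}. We give direct proofs in our two settings.

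\begin{lemma}\label{lma:mc}
In case \textup{(ii)} of Theorem \ref{thm:rough}, the bounds \eqref{eq:div} hold locally in $O$ with respect to $m$.
\end{lemma}

\begin{proof}
We contract towards $q_i$. Let $\varphi\ge0$ be Lipschitz with compact support in $O$. Let $\varphi_\lambda(y)$ be the maximum of $\varphi(y')$ over all $y'\in\spt\varphi$ with $y\in\{y'\}_\lambda$, and let it be zero if there is no such $y'$. By Lemma \ref{lma:reg} the maximizers from $\spt\varphi$ to $q_i$ form a compact family. So for $c>0$ the set $\{\varphi_\lambda\ge c\}=\{\varphi\ge c\}_\lambda$ is compact. Integrating \eqref{eq:mc} over $c$ gives
\[
 \int\frac{\varphi_\lambda-\varphi}{\lambda}\,dm\ge-C\int\varphi\,dm .
\]
For small $\lambda$ the integrand on the left is bounded above, and it is supported in a fixed compact subset of $O$.

Let $\varphi$ and $B_i$ be differentiable at $y$. Every maximizer through $y$ to $q_i$ has tangent $V_i(y)$ there. By the uniform $C^{1,\alpha/2}$ bound, every admissible $y'$ equals $y-\lambda\ell(y,q_i)V_i(y)+o(\lambda)$. Therefore
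\[
 \limsup_{\lambda\downarrow0}\frac{\varphi_\lambda(y)-\varphi(y)}{\lambda}\le-\ell(y,q_i)\,V_i\cdot\nabla\varphi(y).
\]
The values of $\lambda$ with no admissible $y'$ cause no trouble, because either $\varphi(y)>0$ or $\nabla\varphi(y)=0$. Fatou's lemma gives $\Div(\ell(\cdot,q_i)V_i)\ge-C$. Since $\ell(\cdot,q_i)$ is positive and locally Lipschitz, the bound for $V_i$ follows. Reversing time gives the bound for $V_0$.
\end{proof}

\begin{lemma}\label{lma:sob}
In case \textup{(i)} of Theorem \ref{thm:rough}, the bounds \eqref{eq:div} hold locally in $O$ with respect to $m=\vol_g$.
\end{lemma}

\begin{proof}
We may assume $p<\infty$, and by time symmetry it is enough to treat $V_0$. The smooth metrics $g_\eps=g*\rho_\eps$ satisfy \eqref{eq:flat}. Apply \eqref{eq:ric} to constant fields and use Lemma \ref{lma:moll}. After enlarging $\kappa$ we get, on $\{|y|<3\}$,
\[
 \Ric[g_\eps](v,v)\ge-\kappa-f_\eps
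\]
for all $g_\eps$-unit vectors $v$ of slope at most $1/2$. Here $f_\eps\ge0$ and $f_\eps\to0$ in $L^{p/2}$.

We now use the computation of Petersen and Wei \cite{PW}. Take a unit speed $g_\eps$-maximizer from $o$ to a point of $O$. Its tangent has slope at most $1/2$ by Lemma \ref{lma:reg}. Let $J(s)$ be the volume density along it in polar coordinates at $o$, and put $\theta=J'/J$. Then $\theta'+\theta^2/n\le\kappa+f_\eps$. Put
\[
 \bar\theta(s)=\sqrt{n\kappa}\coth\big(s\sqrt{\kappa/n}\big),\qquad \psi=(\theta-\bar\theta)_+.
\]
We have $\psi(0+)=0$ and $\psi'+\psi^2/n+2\psi\bar\theta/n\le f_\eps$. Since $p-1>n$ and $\bar\theta>0$,
\[
 (\psi^{p-1}J)'\le(p-1)f_\eps\psi^{p-2}J-\Big(\frac{p-1}{n}-1\Big)\psi^pJ .
\]
Integration and H\"older's inequality give $\int\psi^pJ\,ds\le C\int f_\eps^{p/2}J\,ds$. The cut locus has measure zero, so integrating over the directions shows that $\psi\to0$ in $L^p(O)$.

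Define $A^\eps$ and $V_0^\eps$ by \eqref{eq:AB} for $g_\eps$. Let $\varphi\ge0$ be a test function in $O$, and integrate by parts along each ray up to its cut point. The boundary terms have the favourable sign, so
\[
 -\int V_0^\eps\cdot\nabla\varphi\,d\vol_{g_\eps}\le\int\big(\bar\theta(A^\eps)+\psi\big)\varphi\,d\vol_{g_\eps}.
\]
The functions $\bar\theta(A^\eps)$ are locally bounded in $O$, uniformly in $\eps$.

By Lemma \ref{lma:reg}, the $g_\eps$-maximizers from $o$ to a point $y\in O$ subconverge in $C^1$. Each limit is a $g$-maximizer, because a fixed $g$-maximizer is $g_\eps$-timelike for small $\eps$ and its lengths converge. Thus along a sequence $\eps\downarrow0$ we have $V_0^\eps\to V_0$ boundedly and almost everywhere. We can therefore pass to the limit.
\end{proof}

Next comes the entropy estimate. We state it in a form which also covers null geodesics.

\begin{lemma}\label{lma:key}
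Let $O\subset\R^d$ be open, $d\ge2$, and let $m$ have a continuous positive density. Let $A$ and $e_1,e_2\ge0$ be locally Lipschitz functions, and let $V_0,V_1,V_2$ be locally bounded measurable vector fields. Let $\mathsf a$ be a measurable field of symmetric matrices with eigenvalues in $[1/2,2]$. Write
\[
 e=e_1+e_2,\qquad G=|\nabla e_1|^2+|\nabla e_2|^2,\qquad Z=\{e=0\}.
\]
Suppose that on each relatively compact open subset of $O$ there is a constant $C$ for which \eqref{eq:div} holds and, almost everywhere and for $i=1,2$,
\begin{gather}
 V_0\cdot\nabla A\ge1/C,\qquad |V_0\cdot\nabla e_i|\le C(G+e),\label{eq:tangent}\\
 |V_0-V_i-\mathsf a\nabla e_i|\le2^{-d-10}\sqrt G+Ce.\label{eq:elliptic}
\end{gather}
If $Z\cap\{A\ge c\}$ is compact for some $c\in\R$, then $A\le c$ on $Z$.
\end{lemma}

\begin{proof}
Suppose that $K=Z\cap\{A\ge c\}$ is compact and that $A$ attains its maximum over $K$ at a point $z$ with $A(z)>c$. Fix a relatively compact open neighbourhood $O'$ of $K$ in $O$. Let $0<\sigma<1$ and $u=\sigma+e$. For a Lipschitz function $\zeta\ge0$ with compact support in $O'$, put
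\[
 D=\int\zeta^2u^{-d-1}G\,dm,\qquad S=\int\big(\zeta^2u^{-d}+|\nabla\zeta|^2u^{1-d}\big)\,dm .
\]
The constants $C$ below do not depend on $\sigma$ or $\zeta$. The functions $u$ and $G$ are bounded on $O'$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cross}
 \int\zeta|\nabla\zeta|\,u^{-d}\big(\sqrt G+u\big)\,dm\le\sqrt{DS}+CS .
\end{equation}

We first show that
\begin{equation}\label{eq:cacc}
 D\le CS.
\end{equation}
For $j=1,2$ let
\[
 w_j=\sigma+e_1+je_2,\qquad W_j=(V_0-V_1)+j(V_0-V_2).
\]
Then $u\le w_j\le2u$ and $\Div W_j\le C$. As in Moser's method we test with a negative power, namely $\zeta^2w_j^{-d}$. This gives
\[
 d\int\zeta^2w_j^{-d-1}W_j\cdot\nabla w_j\,dm\le C\int\zeta^2w_j^{-d}\,dm+2\int\zeta w_j^{-d}\,W_j\cdot\nabla\zeta\,dm .
\]
By \eqref{eq:elliptic} and $|\nabla w_j|\le3\sqrt G$ we have
\[
 W_j\cdot\nabla w_j\ge\tfrac12|\nabla w_j|^2-9\cdot2^{-d-10}G-Cu,\qquad |W_j|\le C\big(\sqrt G+u\big).
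\]
Together with \eqref{eq:cross} this yields
\[
 2^{-d-2}\int\zeta^2u^{-d-1}|\nabla w_j|^2\,dm\le9\cdot2^{-d-10}D+C\sqrt{DS}+CS .
\]
Now $\nabla e_1=2\nabla w_1-\nabla w_2$ and $\nabla e_2=\nabla w_2-\nabla w_1$, so $G\le7(|\nabla w_1|^2+|\nabla w_2|^2)$. Summing over $j$ gives $D\le\frac{126}{256}D+C\sqrt{DS}+CS$, and \eqref{eq:cacc} follows.

Next we transport the weight $u^{-d}$ along $V_1$. Testing $\Div V_1\ge-C$ with $\zeta^2u^{-d}$ gives
\[
 \int u^{-d}\,V_1\cdot\nabla(\zeta^2)\,dm\le CS+d\int\zeta^2u^{-d-1}V_1\cdot\nabla u\,dm .
\]
By \eqref{eq:tangent} and \eqref{eq:elliptic} we have $|V_1\cdot\nabla u|\le C(G+u)$. So the right-hand side is at most $C(D+S)$. By \eqref{eq:elliptic} and \eqref{eq:cross}, replacing $V_1$ by $V_0$ on the left costs at most $C\sqrt{DS}+CS$. With \eqref{eq:cacc} we obtain
\begin{equation}\label{eq:transport}
 \int u^{-d}\,V_0\cdot\nabla(\zeta^2)\,dm\le CS .
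\end{equation}

Finally we localize to a short range of values of $A$ around $A(z)$. Let $0<h<A(z)-c$ and $\tau=(A-A(z)+h)_+$. Choose a Lipschitz function $0\le\chi\le1$ with compact support in $O'\cap\{A<A(z)+h\}$, equal to $1$ on an open neighbourhood $U$ of $K$. Take $\zeta=\chi\tau^{(d+1)/2}$.

The compact set $\spt\zeta\setminus U$ does not meet $Z$. Its contribution to both sides of \eqref{eq:transport} is therefore bounded independently of $\sigma$. Almost everywhere in $U$ we have
\[
 V_0\cdot\nabla(\zeta^2)\ge\tau^d/C,\qquad \zeta^2\le2h\tau^d,\qquad |\nabla\zeta|^2\le C\tau^{d-1}.
\]
Consequently
\[
 \int_U(\tau/u)^d\,dm\le Ch\int_U(\tau/u)^d\,dm+C\int_U(\tau/u)^{d-1}\,dm+C',
\]
where $C$ is independent of $h$ and $\sigma$, and $C'$ is independent of $\sigma$. Fix $h$ with $Ch\le1/2$. Young's inequality then bounds $\int_U(\tau/u)^d\,dm$ independently of $\sigma$. By monotone convergence $(\tau/e)^d$ is integrable near $z$. But $\tau(z)=h>0$ and $e(y)\le C|y-z|$, while $|y-z|^{-d}$ is not integrable near $z$. This contradiction proves the lemma.
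\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:rough} and \ref{thm:lip}]
Suppose that $\gamma_1$ and $\gamma_2$ branch at a point where their tangent is timelike. By time symmetry we may assume that they are future directed. Take normalized coordinates at this point, with $\partial_t$ as the tangent direction. By (F2), at every sufficiently small scale $r$ both curves contain graphs over $-1\le t\le1$ of slope at most $\delta$, which agree for $t\le0$. Let $o$ be their common point at time $-1$, and let $q_i$ be the point of $\gamma_i$ at time $1$. Since the curves branch, we can choose the scale so that $q_1\ne q_2$.

We use \eqref{eq:AB} and put $e_i=B_i-A$. The reverse triangle inequality gives $e_i\ge0$, with equality exactly on the maximizers from $o$ to $q_i$. Lemma \ref{lma:mc} or Lemma \ref{lma:sob} gives \eqref{eq:div}. Since $V_0$ and $V_i$ are unit timelike vectors,
\[
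 V_0\cdot\nabla A=1,\qquad 2V_0\cdot\nabla e_i=\nabla e_i\cdot g^{-1}\nabla e_i .
\]
This proves \eqref{eq:tangent}. The matrix $\mathsf a=g^{-1}+2V_0\otimes V_0$ is within $C\sqrt\delta$ of the identity, and
\[
 V_0-V_i=g^{-1}\nabla e_i=\mathsf a\nabla e_i-2(V_0\cdot\nabla e_i)V_0 .
\]
The last term has norm at most $C|\nabla e_i|^2\le C\sqrt\delta\,|\nabla e_i|$, where $C$ depends only on $n$ and $\alpha$. So \eqref{eq:elliptic} holds with $d=n+1$, provided that $\delta$ was chosen small in terms of $n$ and $\alpha$.

Let $Z_0$ be the set of points which lie both on a maximizer from $o$ to $q_1$ and on a maximizer from $o$ to $q_2$. It is compact by Lemma \ref{lma:reg}(a). It has no point at time $1$, because $q_1\ne q_2$. All chords of these maximizers have slope at most $\delta+C_0\sqrt\delta$. Hence $Z_0\setminus\{o\}\subset O$, and so $Z=Z_0\setminus\{o\}$. Since $A$ tends to zero at $o$, the set $Z\cap\{A\ge1/2\}$ is compact. But the origin belongs to $Z$ and $A(0)>1/2$. This contradicts Lemma \ref{lma:key} and proves Theorem \ref{thm:rough}.

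A locally Lipschitz metric belongs to every $W^{1,p}_{\mathrm{loc}}$. By (F2) its timelike maximizers have timelike tangents at all points. Theorem \ref{thm:lip} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
Let $Y\subset I^+(o)$ be the set of interior points of timelike maximizers from $o$. Two maximizers from $o$ to a point of $Y$ can be prolonged, as maximizers, by the same arc. They therefore coincide, by Theorem \ref{thm:lip} and the absence of closed causal curves.

It remains to show that $Y$ has full measure. The sets $E_\lambda$ are compact by (F3), and $Y$ is a countable union of such sets. Let $E\subset I^+(o)\setminus Y$ be compact, so that $E_\lambda\cap E=\emptyset$. A limit point $y$ of the sets $E_\lambda$ as $\lambda\downarrow0$ lies on a maximizer from $o$ to some $y'\in E$, with $\ell(o,y)=\ell(o,y')>0$. By (F2) we have $y=y'$. Hence $\vol_g(E_\lambda)\to0$, and \eqref{eq:bm} gives $\vol_g(E)=0$.
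\end{proof}

\begin{remark}
The curvature bound cannot be dropped, even for $C^1$ metrics. Here is a standard example. Let $1<\beta<2$ and consider the Riemannian metric $k=dx_1^2+(1+|x_1|^\beta)\,dx_2^2$ on the plane. Put $f(s)=(|s|^\beta/(1+|s|^\beta))^{1/2}$. The function $x_2+\int_0^{x_1}f$ has $k$-gradient of length one, so its gradient curves $\gamma$ minimize length. They satisfy $x_1'=f(x_1)$, and hence may leave the axis $x_1=0$ at any time. In the spacetime $-dt^2+k$ the curves $s\mapsto(cs,\gamma(s))$ are branching maximizers. They are timelike for $c>1$ and null for $c=1$.
\end{remark}

\section{Proof for the null nonbranching}\label{sec:null}

The time separation vanishes along a null maximizer and is not Lipschitz near it. We replace it by the arrival time of light, whose graph is a light cone. The excess becomes the gap in time between the future cone of $o$ and the past cone of $q_i$. The two cones see the metric at different points. For a Lipschitz metric the resulting error is of the order of the excess, and Lemma \ref{lma:key} allows exactly such an error.

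\begin{proof}[Proof of Theorem \ref{thm:null}]
If $n=1$, null maximizers are $C^1$ integral curves of a locally Lipschitz line field, and so they do not branch. Let $n\ge2$, and suppose that two future directed null maximizers branch. The past directed case is symmetric. Take normalized coordinates at the branching point. Let $o=(-1,\bar o)$ be the common point of the curves at time $-1$, and let $q_i=(1,\bar q_i)$ be their points at time $1$. Choose the scale so that $\bar q_1\ne\bar q_2$.

For $x\in\R^n$ with $|x|<10$ define
\[
 A(x)=\inf\{t:(t,x)\in I^+(o)\},\qquad B_i(x)=\sup\{t:(t,x)\in I^-(q_i)\}.
\]
The bounds on the cones show that these functions are $2$-Lipschitz, that $A(\bar o)=-1$ and $B_i(\bar q_i)=1$, and that
\begin{equation}\label{eq:cones}
 A(x)\ge-1+\tfrac12|x-\bar o|,\qquad B_i(x)\le1-\tfrac12|x-\bar q_i|.
\end{equation}
Since $q_i\notin I^+(o)$, the functions $e_i=A-B_i$ are nonnegative. By (F3) we have $A(0)\le0\le B_i(0)$, and so $A(0)=B_1(0)=B_2(0)=0$.

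Let $O=\{|x|<10\}\setminus\{\bar o,\bar q_1,\bar q_2\}$, and let $m$ be Lebesgue measure. Put
\[
 K=\{e_1=e_2=0\}\cap\{A\ge-1/2\}.
\]
By \eqref{eq:cones} this set lies in $\{|x|\le6\}$. It does not contain $\bar o$. It does not contain $\bar q_1$ or $\bar q_2$ either, since $B_1\ne B_2$ at these points. So $K$ is a compact subset of $O$, and it contains a point where $A>-1/2$. This will contradict Lemma \ref{lma:key} once we verify its hypotheses.

With $\mu,\nu$ running over the spatial indices, define
\[
 H(t,x,\xi)=g^{00}-2g^{0\mu}\xi_\mu+g^{\mu\nu}\xi_\mu\xi_\nu,\qquad
 V[w]^\mu=g^{\mu\nu}\partial_\nu w-g^{\mu0}.
\]
In $V[w]$ the coefficients are evaluated at $(w(x),x)$. Put $V_0=V[A]$ and $V_i=V[B_i]$. We claim that \eqref{eq:div} holds locally in $O$ and that almost everywhere
\begin{equation}\label{eq:eik}
 H(A,x,\nabla A)=0,\qquad H(B_i,x,\nabla B_i)=0 .
\end{equation}
The reflection $t\mapsto-t$ turns $-B_i$ into an arrival time with field $-V_i$. So it is enough to treat $A$.

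We first pass to smooth metrics with narrower cones, following \cite{CG}. Let $g_\eps=g*\rho_\eps+\Lambda\eps\,dt^2$, where $\Lambda$ is large compared with the Lipschitz constant of $g$. A $g_\eps$-causal vector $v$ at a point is then $g$-timelike on the ball of radius $2\eps$ around that point. If $v$ is $g_\eps$-null, we also have $g(v,v)\ge-C\eps|v|^2$ on this ball. The hypothesis thus applies to the constant field $v$. Lemma \ref{lma:moll} with $p=\infty$ gives
\begin{equation}\label{eq:nullric}
 \Ric[g_\eps](v,v)\ge-C|v|^2\qquad\text{for $g_\eps$-null vectors $v$ over }\B .
\end{equation}
Here and below the constants are independent of $\eps$. The first derivatives of $g_\eps$ are uniformly bounded. Define $A^\eps$, $H^\eps$ and $V_0^\eps$ as above, using $g_\eps$. Then $A^\eps\ge A$. A piecewise smooth $g$-timelike curve is $g_\eps$-timelike for small $\eps$, so $A^\eps\to A$. The convergence is uniform because the functions are $2$-Lipschitz.

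Fix $x_0\in O$ and put $y_0=(A^\eps(x_0),x_0)$. An achronal null $g_\eps$-geodesic joins $o$ to $y_0$. No interior point $o'$ of this geodesic is conjugate to $y_0$. So the nearby null geodesics from $o'$ sweep out a smooth null hypersurface $t=\phi(x)$ through $y_0$. It lies in the causal future of $o$, and hence $\phi\ge A^\eps$, with equality at $x_0$. Thus $H^\eps(A^\eps,x,\nabla A^\eps)=0$ wherever $A^\eps$ is differentiable. For fixed $\eps$, taking $o'$ at a small fixed distance from $y_0$ gives upper barriers with locally bounded Hessians. So $A^\eps$ is locally semiconcave in $O$.

Now take $o'$ halfway in time between $o$ and $y_0$. Let $f=\phi(x)-t$, and let $L$ be its $g_\eps$-gradient. On the hypersurface $L$ is future null. We have $|\nabla\phi(x_0)|\le2$, so $|L(y_0)|$ is comparable to $1$. Parametrize the geodesic affinely with final tangent $L(y_0)$. Since the Christoffel symbols and the Euclidean length of the geodesic are bounded, its tangent has norm comparable to $1$ throughout. Its affine length from $o'$ is therefore at least $|x_0-\bar o|/C$. By the Raychaudhuri equation and \eqref{eq:nullric}, the null expansion of the cone of $o'$ satisfies $\theta'\le-\theta^2/(n-1)+C$. Hence
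\[
 \theta(y_0)\le C+C/|x_0-\bar o| .
\]

Choose a null vector $\underline L$ at $y_0$, of bounded norm, with $g_\eps(L,\underline L)=-1$. Taking the trace of the $g_\eps$-Hessian of $f$ in a null frame gives
\[
 \Box_{g_\eps}f=\theta-2\Hess f(L,\underline L)=\theta-\underline L\big(g_\eps(L,L)\big)\qquad\text{at }y_0 .
\]
The function $g_\eps(L,L)=H^\eps(t,x,\nabla\phi(x))$ vanishes on the hypersurface. Its differential at $y_0$ is therefore $\partial_tH^\eps\,(dt-d\phi)$, which is bounded. Moreover $\Box_{g_\eps}f-g_\eps^{\mu\nu}\partial_\mu\partial_\nu\phi$ is bounded at $y_0$. It follows that
\[
 g_\eps^{\mu\nu}(y_0)\,\partial_\mu\partial_\nu\phi(x_0)\le C+C/|x_0-\bar o| .
\]
The same bound holds for $A^\eps$ at its points of twice differentiability, because $\phi$ touches it from above. By semiconcavity the singular part of the Hessian of $A^\eps$ is nonpositive. The coefficients of $V_0^\eps$ are uniformly Lipschitz in $x$. Therefore $\Div V_0^\eps\le C$ locally in $O$, uniformly in $\eps$.

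We let $\eps\downarrow0$. The fields $V_0^\eps$ converge weakly to $V_0$, so $\Div V_0\le C$ locally. The nonnegative measures $C-\Div V_0^\eps$ have locally bounded mass, and $A^\eps\to A$ uniformly. Integration by parts and the weak convergence of $\nabla A^\eps$ thus give, for every smooth cutoff $\chi\ge0$ in $O$,
\[
 \int\chi\,(V_0^\eps-V_0)\cdot\nabla(A^\eps-A)\,dx\to0 .
\]
Let $\mathsf a(x)$ be the matrix $(g^{\mu\nu}(A(x),x))$. Its eigenvalues lie in $[1/2,2]$, and $V_0^\eps-V_0-\mathsf a\nabla(A^\eps-A)\to0$ uniformly. Hence $\nabla A^\eps\to\nabla A$ in $L^2_{\mathrm{loc}}(O)$, and \eqref{eq:eik} follows. This proves the claim.

It remains to check \eqref{eq:tangent} and \eqref{eq:elliptic}. The points $(A(x),x)$ and $(B_i(x),x)$ are at distance $e_i(x)$. Since $g$ is Lipschitz, we get
\[
 |V_0-V_i-\mathsf a\nabla e_i|\le Ce_i,\qquad |H(A,x,\nabla B_i)|\le Ce_i ,
\]
where the second inequality uses \eqref{eq:eik}. The first inequality gives \eqref{eq:elliptic}. Expanding $H$ around $\nabla A$ and using \eqref{eq:eik} again, we find
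\[
 H(A,x,\nabla B_i)=-2V_0\cdot\nabla e_i+\nabla e_i\cdot\mathsf a\nabla e_i,\qquad
 V_0\cdot\nabla A=-g^{00}+g^{0\mu}\partial_\mu A\ge\tfrac12 .
\]
These relations give \eqref{eq:tangent}. Lemma \ref{lma:key}, with $d=n$ and $c=-1/2$, now yields $A(0)\le-1/2$. Since $A(0)=0$, this is a contradiction.
\end{proof}

\end{document}
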